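\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{\medskip\noindent{\bf Proof :}\hspace{1em}}{\hfill$\Box$\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Two Open Cases of the Colorful Carath\'eodory Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $b\in\R^n$ lie in the cone of each of $m$ point sets, called colors, and give the colors quotas that add up to $n$. By B\'ar\'any's theorem, $b$ lies in the cone of a selection of points that respects the quotas. In 2017, Meunier, Mulzer, Sarrabezolles and Stein showed how to find one in polynomial time when there are two colors. We give a Las Vegas polynomial time algorithm for every fixed number of colors. For $n$ colors of quota one, which is the classical problem, it takes expected time $4^n$ times a polynomial, whereas exhaustive search tries $n^n$ selections.

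Mulzer and Stein asked whether the problem becomes polynomial if $\poly(n)$ colors are available, or if each color may be used $O(1)$ times. We answer both questions in the affirmative, by a deterministic algorithm that needs only $O(n)$ colors.
\end{abstract}

\section{Introduction}
\label{sec.intro}

The colorful Carath\'eodory theorem of B\'ar\'any \cite{Bar} states that if $b\in\R^n$ lies in the cone of each of the sets $C_1,\dots,C_n$, then it lies in the cone of $n$ points, one from each set. Finding these points is a basic total search problem of discrete geometry. The computation of Tverberg partitions and of centerpoints reduces to it \cite{Sar,BO}, and a close relative of it captures Nash equilibria of bimatrix games \cite{MeS}. In this paper we settle two open cases of the problem.

Let us recall what is known. B\'ar\'any and Onn \cite{BO} raised the complexity question and gave an algorithm whose running time depends polynomially on a condition number of the input. Meunier, Mulzer, Sarrabezolles and Stein \cite{MMSS} placed the problem in PPAD $\cap$ PLS. They also studied the version with {\em quotas}, in which $\kappa_i$ points may be taken from $C_i$ and $\sum_i\kappa_i=n$, and solved it in polynomial time for two colors. Mulzer and Stein \cite{MuS} considered two relaxations of the convex hull form of the problem. For fixed $\epsilon>0$ they find, in polynomial time, a solution that uses each color at most $\lceil\epsilon n\rceil$ times. Given $\Theta(n^2\log n)$ colors, they find a solution that uses each color at most once, in time $n^{O(\log n)}$.

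This work leaves two natural problems. The first is to go beyond two colors. We know of no polynomial time algorithm for three colors, and of no $2^{O(n)}$ time algorithm for $n$ colors. The second was posed in \cite{MuS}: does polynomial time suffice when $\poly(n)$ colors are given, or when each color may be used $O(1)$ times?

Write $L$ for the length of the input. For the first problem we give a Las Vegas algorithm with expected running time
\[
\poly(L)\cdot\prod_{i=1}^m \frac{(\kappa_i+1)^{\kappa_i+1}}{\kappa_i^{\kappa_i}} .
\]
This is polynomial for every fixed $m$, and it is $4^n\poly(L)$ when all quotas are one (Theorem \ref{thm.main}). For the second problem we show that $O(n)$ colors suffice, and that the algorithm can be deterministic (Theorem \ref{thm.many}). As a consequence, $N$ points in $\R^d$ can be split into $\Omega(N/d)$ parts with intersecting convex hulls in deterministic time polynomial in the input length, for unbounded $d$.

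Both algorithms are weakly polynomial in the cases where they are polynomial. We do not obtain a polynomial time algorithm for exactly $n$ colors of quota one.

\subsection{New techniques}
\label{sec.tech}

\noindent{\bf First problem:}
Our approach resembles the method by which Mehta, Vazirani and Yazdanbod \cite{MVY}, extending Adsul et al.\ \cite{AGMS}, find a symmetric equilibrium of a symmetric rank 1 game. They move the nonconvex part of the problem into a scalar parameter. For each value of the parameter, a linear program solves {\em some} member of a family of instances. The value that yields the given instance is a one-dimensional fixed point, and binary search finds it. The two-color algorithm of \cite{MMSS} has the same shape.

We use a parameterized linear program with one parameter $\mu_i$ per color. Every optimal basis has $b$ in its cone, so it solves the problem for {\em some} vector of quotas, which we call its type. It remains to find the parameters that produce the prescribed type. With three or more colors this is a fixed point problem in two or more dimensions. Binary search no longer applies, and such problems are PPAD-hard in general.

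The new step is to make the right-hand side of the program random. We draw it uniformly from a polytope $K(\mu)$ that is a Minkowski sum of simplices, one per color. The optimal bases cut $K(\mu)$ into cells, and the cells of a given type have total volume proportional to a mixed volume. This has two effects. First, the expected type minus the prescribed type becomes the gradient of a convex function of $\log\mu$, so the fixed point can be found by gradient descent in any dimension. Second, the Alexandrov--Fenchel inequality shows that at this fixed point the prescribed type is hit {\em exactly} with good probability.

Several ingredients come from the study of mixed volumes. Adiprasito et al.\ \cite{ABPPPS} related colorful simplices to Minkowski sums of simplices by Gale duality, in order to count them. The cells form a mixed subdivision in the sense of \cite{HS}. Our lower bound on a coefficient is a capacity bound of the kind introduced by Gurvits \cite{Gur}, in the form given by Br\"and\'en, Leake and Pak \cite{BLP}. Scaling the summands and then sampling has been used to approximate mixed volumes by Dyer, Gritzmann and Hufnagel \cite{DGH} and, together with capacity and subdivisions, by Narayanan and Roy \cite{NR}. What we add is a parameterized program that turns this machinery into a search algorithm for B\'ar\'any's theorem.
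\medskip

\noindent{\bf Second problem:}
Here a short argument suffices, and it is independent of the first. A selection fails exactly when some vector $y$ separates it from $b$, and {\em every} color contains a point that rules out any given $y$. So any color can play the role of a separation oracle. Vaidya's cutting plane method \cite{Vai} keeps only $O(n)$ cuts at a time. We take each new cut from an idle color, and release the color when its cut is discarded.

\section{Preliminaries}
\label{sec.prel}

For a finite set $S\subset\R^n$, let $\pos(S)$ be the set of its nonnegative combinations. We write $[m]=\{1,\dots,m\}$ and $\lambda^k=\prod_i\lambda_i^{k_i}$, and $k(J)=\sum_{i\in J}k_i$ for $J\subseteq[m]$.

\begin{definition}
An {\em instance} consists of a nonzero vector $b\in\Z^n$ and finite sets $C_1,\dots,C_m\subset\Z^n$ with $b\in\pos(C_i)$ for every $i$. Given positive integers $\kappa_1,\dots,\kappa_m$, a {\em $\kappa$-selection} is a family of subsets $S_i\subseteq C_i$ such that $|S_i|\le\kappa_i$ for all $i$ and $b\in\pos(\bigcup_i S_i)$.
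\end{definition}

In the convex hull form of the problem, the colors lie in $\R^d$ and contain the origin in their convex hulls. It is the special case obtained by replacing each point $a$ with $(a,1)$ and taking $b=(0,\dots,0,1)$ and $n=d+1$.

By linear programming we may discard points so that each $C_i$ is linearly independent and
\begin{equation}\label{eq.w}
b=\sum_{a\in C_i}w_a\,a,\qquad w_a>0,
\end{equation}
with rational weights of polynomial length. We assume this from now on, and put $r_i=|C_i|$. Points of different colors are always regarded as distinct.

Let $K_1,\dots,K_m\subset\R^D$ be nonempty compact convex sets. By Minkowski's theorem, for $\mu\ge0$,
\begin{equation}\label{eq.mink}
\vol\Big(\sum_i\mu_iK_i\Big)=\sum_{e_1+\dots+e_m=D}\frac{D!}{e_1!\cdots e_m!}\,V(K_1[e_1],\dots,K_m[e_m])\,\mu^e ,
\end{equation}
where $V$ is the mixed volume and $K[e]$ stands for $e$ copies of $K$. Mixed volumes are nonnegative, continuous and monotone under inclusion; see \cite{Sch}.

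Call a finite nonnegative sequence $(p_t)$ {\em log-concave} if $p_j^{\,l-i}\ge p_i^{\,l-j}p_l^{\,j-i}$ whenever $i<j<l$. The support of such a sequence is an interval. We use three known results.

\begin{theorem}[Alexandrov--Fenchel; see \cite{Sch}]\label{thm.af}
For nonempty compact convex sets $X,Y,Z_1,\dots,Z_{D-E}\subset\R^D$, the sequence $V(X[s],Y[E-s],Z_1,\dots,Z_{D-E})$, $s=0,\dots,E$, is log-concave.
\end{theorem}

\noindent For full-dimensional sets all terms are positive and this is the usual inequality. The general case follows by continuity.

\begin{theorem}[\cite{DFK,LV}]\label{thm.sample}
Let $K\subset\R^D$ be a full-dimensional polytope, given as a rational linear image of a rational polytope, with description length $\ell$. Given $t$, a randomized algorithm outputs in time $\poly(\ell,t)$ a rational point $z$ with the following property: $z$ can be coupled with a uniform point $Z\in K$ so that $\|z-Z\|\le2^{-t}$ with probability at least $1-2^{-t}$.
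\end{theorem}

\begin{theorem}[Rado \cite{Rado}]\label{thm.rado}
Given sets of vectors $V_1,\dots,V_m$ and nonnegative integers $k_i$, one can choose $k_i$ vectors from each $V_i$, all linearly independent, iff $k(J)\le\dim\mathrm{span}(\bigcup_{i\in J}V_i)$ for every $J\subseteq[m]$.
\end{theorem}

\section{Efficient Algorithm for a Fixed Number of Colors}
\label{sec.few}

Throughout this section $\sum_i\kappa_i=n$. Define
\[
q(x)=\frac{x^x}{(x+1)^{x+1}},\qquad q_\kappa=\prod_{i=1}^m q(\kappa_i).
\]
The function $q$ is decreasing, $q(1)=1/4$, and $1/q(x)\le e(x+1)$. Hence $2^m\le 1/q_\kappa\le(e(n+1))^m$. Also $1/q_\kappa\le4^n$.

For $J\subseteq[m]$, let $\rho(J)$ be the dimension of the span of $\bigcup_{i\in J}C_i$. We begin by removing colors that are not needed.

\begin{lemma}\label{lem.normal}
In time $2^m\poly(L)$ we can either find a $\kappa$-selection, or reduce to an instance with a subset of the colors and no larger quotas, in which $m\ge2$ and
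\begin{equation}\label{eq.strict}
\rho([m])=\kappa([m])=n,\qquad \rho(J)\ge\kappa(J)+1\ \text{ for all }\ \emptyset\ne J\subsetneq[m].
\end{equation}
\end{lemma}
\begin{proof}
Let $I$ be an inclusion-minimal nonempty set with $\rho(I)\le\kappa(I)$. It exists because $\rho([m])\le n$. If $I=\{i\}$, then $|C_i|\le\kappa_i$ and we output $C_i$.

Otherwise discard the colors outside $I$, and fix $j\in I$. By minimality, $\rho(I)\ge\rho(I\setminus\{j\})\ge\kappa(I)-\kappa_j+1$. So we can lower $\kappa_j$ by $\kappa(I)-\rho(I)$, and it stays positive. The span of the remaining colors contains $b$. Keep $\rho(I)$ coordinates on which this span projects injectively, and delete the others. Now (\ref{eq.strict}) holds, again by minimality.
\end{proof}

The reduction does not decrease $q_\kappa$, so we assume (\ref{eq.strict}) for the rest of the section.

Let $V_i$ consist of the vectors $w_aa$, for $a\in C_i$, together with one copy of $-b$. By (\ref{eq.w}), these $r_i+1$ vectors sum to zero, and they have rank $r_i$. Let $A$ be the $n\times N$ matrix whose columns are the blocks $V_1,\dots,V_m$. A {\em basis} $B$ is a set of $n$ linearly independent columns. Its {\em type} is the vector $k(B)\in\Z^m$ that counts its columns in each block. Clearly $k_i(B)\le r_i$.

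To avoid ties, put $\tilde b=b+(\epsilon,\epsilon^2,\dots,\epsilon^n)$. For every basis $B$, each entry of $A_B^{-1}\tilde b$ is a nonzero polynomial in $\epsilon$ with coefficients of polynomial length. So for a suitable $\epsilon=2^{-\poly(L)}$ no such entry vanishes, and $A_B^{-1}\tilde b>0$ implies $A_B^{-1}b\ge0$. Call $B$ {\em feasible} if $A_B^{-1}\tilde b>0$.

\begin{lemma}\label{lem.basis}
A feasible basis of type $\kappa$ yields a $\kappa$-selection.
\end{lemma}
\begin{proof}
The vector $b$ is a nonnegative combination of the columns of $B$. Moving the copies of $-b$ to the other side shows that a positive multiple of $b$ is a nonnegative combination of the remaining columns.
\end{proof}

Next we set up the parameterized linear program. For $\mu\in\R^m_{>0}$, let $\hat\mu\in\R^N$ have the entry $\mu_i$ throughout block $i$. Let $H\subset\R^N$ be the space of vectors whose entries sum to zero in each block. For $c\in H$ consider
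\[
LP(\mu,c):\qquad \max\ \ip{\tilde b}{y}\quad\text{s.t.}\quad A^Ty\le\hat\mu+c .
\]
Since each block of $A$ sums to zero, the columns of $A$ positively span $\R^n$. Thus the program is bounded whenever it is feasible. A basis $B$ is {\em optimal} if it is feasible and the point $y$ at which the constraints of $B$ are tight satisfies all the constraints. If the program is feasible, an optimal basis exists and can be found in polynomial time.

The space $W=A^T\R^n$ has dimension $n$ and lies in $H$. Put $D=\dim H-n=\sum_i(r_i-\kappa_i)$, which is positive by (\ref{eq.strict}). Fix a rational linear surjection $\pi:H\to\R^D$ with kernel $W$ and of polynomial length. Let $Q_i\subset H$ be the $r_i$-dimensional simplex of vectors that vanish outside block $i$ and have all entries at least $-1$. Define
\[
K_i=\pi(Q_i),\qquad P(\mu)=\sum_i\mu_iQ_i=\{c\in H: c\ge-\hat\mu\},\qquad K(\mu)=\pi(P(\mu))=\sum_i\mu_iK_i .
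\]
A point $y$ is feasible for $LP(\mu,c)$ iff $c-A^Ty\in P(\mu)$. Therefore the program is feasible iff $\pi(c)\in K(\mu)$.

For a basis $B$, let $Q_i^B$ be the face of $Q_i$ on which the entries indexed by $B\cap V_i$ equal $-1$. It is a simplex of dimension $r_i-k_i(B)$. Put $F_B(\mu)=\sum_i\mu_iQ_i^B$, and call $\pi(F_B(\mu))$ the {\em cell} of $B$. Let $r=(r_1,\dots,r_m)$.

\begin{lemma}\label{lem.cells}
For every basis $B$, the cell of $B$ has volume $\gamma_B\,\mu^{r-k(B)}$, where $\gamma_B>0$ does not depend on $\mu$. The cells of the feasible bases cover $K(\mu)$ and have disjoint interiors. If $B$ is feasible and $\pi(c)$ is in the interior of its cell, then $B$ is the only optimal basis of $LP(\mu,c)$.
\end{lemma}
\begin{proof}
The face $F_B(\mu)$ is a product of simplices, of total dimension $\sum_i(r_i-k_i(B))=D$. If two points of its affine hull differ by $A^Ty$, then $A_B^Ty=0$, and so $y=0$. Hence $\pi$ is injective on this affine hull. Scaling the $i$th factor by $\mu_i$ scales the volume by $\mu_i^{r_i-k_i(B)}$, which proves the first claim.

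A feasible basis $B$ is optimal iff $c-A^Ty\in F_B(\mu)$ for some $y$, that is, iff $\pi(c)$ lies in the cell of $B$. So the cells of feasible bases cover $K(\mu)$.

Suppose $B'\neq B$ is also optimal. As $\tilde b$ is in the interior of $\pos(B)$, the optimal $y$ is unique. Thus $c-A^Ty$ lies in $F_B(\mu)\cap F_{B'}(\mu)$, which is a proper face of $F_B(\mu)$. Then $\pi(c)$ is on the boundary of the cell of $B$. This proves the remaining claims.
\end{proof}

Let $f_k$ be the sum of $\gamma_B$ over the feasible bases of type $k$. Lemma \ref{lem.cells} gives
\begin{equation}\label{eq.vol}
\vol\,K(\mu)=\sum_kf_k\,\mu^{r-k}.
\end{equation}
Comparing with (\ref{eq.mink}), $f_k$ is a multinomial coefficient times $V(K_1[r_1-k_1],\dots,K_m[r_m-k_m])$. Let $f_{\min}$ be the smallest nonzero $f_k$, and let $\mathbf e_1,\dots,\mathbf e_m$ be the unit vectors of $\R^m$.

\begin{lemma}\label{lem.positive}
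We have $f_k>0$ for $k=\kappa$, and for $k=\kappa+\mathbf e_i-\mathbf e_j$ whenever $i\neq j$. Moreover, $\ln(\sum_kf_k/f_{\min})\le\Lambda$ for some $\Lambda=\poly(L)$, $\Lambda\geq 1$, that can be fixed in advance.
\end{lemma}
\begin{proof}
By (\ref{eq.strict}), each of these $k$ is nonnegative and satisfies $k(J)\le\rho(J)$ for all $J$. By Theorem \ref{thm.rado} there is a basis $B$ of type $k$, not necessarily feasible. By Lemma \ref{lem.cells}, the volume of $\sum_i\mu_i\pi(Q_i^B)$ is $\gamma_B\mu^{r-k}$. Since $\pi(Q_i^B)\subseteq K_i$, monotonicity of mixed volumes gives $f_k\ge\gamma_B>0$.

For $\mu=(1,\dots,1)$, the body $K(\mu)$ and all the cells are full-dimensional polytopes whose vertices have polynomial length. So their volumes lie between $2^{-\poly(L)}$ and $2^{\poly(L)}$.
\end{proof}

For $\theta\in\R^m$, take $\mu_i=e^{-\theta_i}$, and define
\[
g(\lambda)=\sum_kf_k\lambda^k,\qquad p_\theta(k)=\frac{f_k\,e^{\ip{\theta}{k}}}{g(e^{\theta_1},\dots,e^{\theta_m})} .
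\]
By (\ref{eq.vol}), $p_\theta(k)$ is the fraction of $K(\mu)$ that is covered by cells of feasible bases of type $k$. This lets us sample from $p_\theta$.

\begin{lemma}\label{lem.sample}
Given $t$ and a rational $\theta$, in time polynomial in $L$, $t$, $\|\theta\|$ and the length of $\theta$ we can output a feasible basis or report failure. The type of the output is within total variation distance $2^{-t}$ of $p_\theta$.
\end{lemma}
\begin{proof}
Let $t'$ be a large enough polynomial in the same quantities. Round each $\mu_i$ to a rational with relative error $2^{-t'}$. This changes every probability by a factor $1\pm O(n2^{-t'})$. Obtain $z$ from Theorem \ref{thm.sample}, applied to $K(\mu)$ and $t'$. Pick $c\in H$ with $\pi(c)=z$, and output an optimal basis of $LP(\mu,c)$. Report failure if the program is infeasible.

There are at most $2^N$ cells, each with at most $N$ facets. The diameter of $K(\mu)$ and the inverse of its volume are at most $2^{u}$, for some $u=\poly(L,\|\theta\|)$. So a uniform point $Z$ lies within $2^{-t'}$ of the boundary of some cell with probability at most $2^{\poly(u,L)-t'}$. Outside this event, and if $\|z-Z\|\le 2^{-t'}$, the points $z$ and $Z$ are interior to the same cell. By Lemma \ref{lem.cells}, the output is then the basis of that cell.
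\end{proof}

We now look for a $\theta$ at which $p_\theta(\kappa)$ is large. Define
\[
G(\theta)=\ln g(e^{\theta_1},\dots,e^{\theta_m})-\ip{\theta}{\kappa},\qquad\text{so that}\qquad p_\theta(\kappa)=f_\kappa\,e^{-G(\theta)} .
\]
The gradient of $G$ is $\mathbb{E}_{p_\theta}[k]-\kappa$, and its Hessian is the covariance matrix of $k$. Thus $G$ is convex, and its minimizers are the parameters at which the expected type equals $\kappa$. The next two lemmas show that there the type equals $\kappa$ with probability at least $q_\kappa$. They follow the method of \cite{Gur,BLP}, and we include the proofs for completeness.

\begin{lemma}\label{lem.uni}
If $p(x)=\sum_{t\ge0}p_tx^t$ is a polynomial with log-concave coefficients and $h\ge1$ is an integer, then $p_h\ge q(h)\inf_{x>0}p(x)/x^h$.
\end{lemma}
\begin{proof}
If $p_h=0$, the support lies on one side of $h$, and the infimum is zero. Otherwise, by log-concavity there is $\beta>0$ with $p_t\le p_h\beta^{t-h}$ for all $t$. Choose $x$ with $\beta x=h/(h+1)$. Then
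\[
\frac{p(x)}{x^h}\le\frac{p_h}{(\beta x)^h(1-\beta x)}=\frac{p_h}{q(h)} .
\]
\end{proof}

\begin{lemma}\label{lem.cap}
$f_\kappa\ge q_\kappa\inf_{\lambda>0}g(\lambda)/\lambda^\kappa$. Consequently, $p_\theta(\kappa)\ge q_\kappa\,e^{\inf G-G(\theta)}$ for every $\theta$.
\end{lemma}
\begin{proof}
Let $g_j(\lambda_{j+1},\dots,\lambda_m)$ be the coefficient of $\lambda_1^{\kappa_1}\cdots\lambda_j^{\kappa_j}$ in $g$. Thus $g_0=g$ and $g_m=f_\kappa$. Fix $j<m$ and positive values $\lambda_{j+2},\dots,\lambda_m$. Put
\[
e_i=r_i-\kappa_i,\qquad E=D-\sum_{i\le j}e_i,\qquad Y=\sum_{i\ge j+2}\lambda_i^{-1}K_i ,
\]
where an empty Minkowski sum is $\{0\}$. Apply (\ref{eq.mink}) to the bodies $K_1,\dots,K_{j+1},Y$ and compare with (\ref{eq.vol}). Up to a positive factor that does not depend on $t$, the coefficient of $\lambda_{j+1}^t$ in $g_j$ equals
\[
\binom{E}{s}\,V(K_1[e_1],\dots,K_j[e_j],K_{j+1}[s],Y[E-s]),\qquad s=r_{j+1}-t ,
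\]
and it is zero if $s\notin[0,E]$. Both factors are log-concave in $s$, the second by Theorem \ref{thm.af}. So $g_j$ has log-concave coefficients as a polynomial in $\lambda_{j+1}$. Lemma \ref{lem.uni} now gives
\[
g_{j+1}(\lambda_{j+2},\dots,\lambda_m)\ \ge\ q(\kappa_{j+1})\inf_{\lambda_{j+1}>0}\ g_j(\lambda_{j+1},\dots,\lambda_m)\big/\lambda_{j+1}^{\kappa_{j+1}} .
\]
Chaining these $m$ inequalities proves the first claim. The second is a restatement of it.
\end{proof}

The following lemma takes the place of the binary search that is used when there is only one parameter.

\begin{lemma}\label{lem.descent}
In time $\poly(L)$ we can compute a rational $\theta$, with $\|\theta\|\le\poly(L)$, such that $G(\theta)\le\inf G+1$ with probability at least $1/2$.
\end{lemma}
\begin{proof}
Keeping a single term of $g$ and using Lemma \ref{lem.positive}, we get
\[
G(\theta)\ge\ln f_{\min}+\max_{i,j}(\theta_i-\theta_j),\qquad G(0)\le\ln f_{\min}+\Lambda .
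\]
Hence $G(0)-\inf G\le\Lambda$. Moreover, on the set $\{G\le G(0)\}$ any two coordinates of $\theta$ differ by at most $\Lambda$. All types have sum $n$, so $G$ does not change when a constant is added to every coordinate. It follows that $G$ has a minimizer $\theta^*\in[0,\Lambda]^m$, and that every $\theta$ with $G(\theta)\le G(0)$ can be shifted into the same cube. For such $\theta$, convexity gives
\begin{equation}\label{eq.gap}
G(\theta)-G(\theta^*)\le\Lambda\,\|\nabla G(\theta)\|_1\le m\Lambda\,\|\nabla G(\theta)\|_2 .
\end{equation}

Put $\delta=1/(m\Lambda)$ and start at $\theta=0$. In each step, average $k-\kappa$ over polynomially many samples from Lemma \ref{lem.sample}, to obtain an estimate $v$ of $\nabla G(\theta)$. If $\|v\|_2\le3\delta/4$, stop. Otherwise replace $\theta$ by $\theta-v/n^2$. Stop in any case after $\lceil11n^2\Lambda/\delta^2\rceil$ steps. By Hoeffding's inequality we can ensure that, with probability at least $1/2$, all the estimates have Euclidean error at most $\delta/4$. Assume that they do.

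Every type has norm at most $n$, so the Hessian of $G$ has norm at most $n^2$. Therefore each step decreases $G$ by at least
\[
\frac1{n^2}\Big(\frac{\|v\|_2^2}{2}-\frac{\delta\|v\|_2}{4}\Big)\ge\frac{3\delta^2}{32n^2} .
\]
As $G(0)-\inf G\le\Lambda$, the process stops by the first rule. At that point $G(\theta)\le G(0)$ and $\|\nabla G(\theta)\|_2\le\delta$, and (\ref{eq.gap}) completes the proof.
\end{proof}

\begin{theorem}\label{thm.main}
Given an instance and quotas with $\sum_i\kappa_i=n$, a Las Vegas algorithm finds a $\kappa$-selection in expected time $\poly(L)/q_\kappa$. In particular:
\begin{enumerate}
\item for every fixed number of colors, the expected running time is polynomial;
\item the colorful Carath\'eodory problem, with $m=n$ and all quotas one, is solved in expected time $4^n\poly(L)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply Lemma \ref{lem.normal}, and then repeat the following round. Compute $\theta$ by Lemma \ref{lem.descent}. Draw a basis by Lemma \ref{lem.sample}, with $t=2n+6$. If the basis has type $\kappa$, output the selection of Lemma \ref{lem.basis} and halt.

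The output is always correct, and a round takes time $\poly(L)$. By Lemma \ref{lem.cap} and $q_\kappa\ge4^{-n}$, a round succeeds with probability at least $\frac12(q_\kappa/e-2^{-t})\ge q_\kappa/6$.
\end{proof}

\section{Efficient Algorithm for Linearly Many Colors}
\label{sec.many}

We use the following properties of the volumetric cutting plane method. Anstreicher \cite{Ans} showed that the method can be run with about $25n$ inequalities.

\begin{theorem}[Vaidya \cite{Vai}]\label{thm.vaidya}
There are an integer constant $c_0$ and a deterministic algorithm that, given $n$, $R$ and $\eta>0$, behaves as follows. It maintains a polytope $P\subset\R^n$, defined at all times by fewer than $c_0n$ inequalities, and initially containing $[-R,R]^n$. An iteration does one of two things:
\begin{enumerate}
\item it deletes an inequality; or
\item it presents a point $y$ to an oracle, receives a nonzero vector $a$, and adds an inequality $\ip{a}{z}\ge\beta$ with $\beta\le\ip{a}{y}$.
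\end{enumerate}
Whatever the oracle answers, the algorithm reaches $\vol\,P<\eta^n$ in time polynomial in $n$, $\log(R/\eta)$ and the length of the answers.
\end{theorem}

\begin{theorem}\label{thm.many}
Given an instance with at least $c_0n$ colors, a selection that uses each color at most once can be found in deterministic polynomial time.
\end{theorem}
\begin{proof}
Let $\omega$ be an integer bound on the sum of the weights in (\ref{eq.w}), valid for every color. Let $U\geq 1$ bound the $\ell_1$-norms of $b$ and of all the points, and put $\eta=1/U$. For a set $S$ of points define
\[
T(S)=\{z\in[-R,R]^n:\ \ip{b}{z}\le-\omega-1,\ \text{ and }\ \ip{a}{z}\ge-1\text{ for all }a\in S\}.
\]
Suppose $b\notin\pos(S)$. By Farkas' lemma there is $z^*$ with $\ip{b}{z^*}\le-\omega-2$ and $\ip{a}{z^*}\ge0$ for all $a\in S$. By Cramer's rule we may take $\|z^*\|_\infty\le R-1$, for some $R=2^{\poly(L)}$ that does not depend on $S$. Then $T(S)$ contains the cube of half-width $\eta$ around $z^*$. Hence
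\begin{equation}\label{eq.T}
\vol\,T(S)<\eta^n\quad\Longrightarrow\quad b\in\pos(S).
\end{equation}

Run the algorithm of Theorem \ref{thm.vaidya}. Some of its inequalities will be labelled by a point, and we call a color {\em idle} if no current inequality is labelled by one of its points. Since there are fewer than $c_0n$ inequalities, some color is always idle. Answer a query $y$ as follows.
\begin{itemize}
\item If $\ip{b}{y}>-\omega-1$, return $-b$, and leave the new inequality unlabelled.
\item Otherwise take an idle color $C_i$. We have $\sum_{a\in C_i}w_a\ip{a}{y}=\ip{b}{y}<-\omega$, so some $a\in C_i$ has $\ip{a}{y}<-1$. Return $a$, and label the new inequality by $a$.
\end{itemize}
Let $S$ be the set of labels of the current inequalities. It contains at most one point of each color. An unlabelled inequality is valid for $T(\emptyset)$, and an inequality labelled by $a$ is implied by $\ip{a}{z}\ge-1$. So $T(S)\subseteq P$ at all times. When the algorithm stops, (\ref{eq.T}) shows that $b\in\pos(S)$.
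\end{proof}

Listing each color several times gives the answer to the other question of \cite{MuS}.

\begin{corollary}
Given an instance and quotas with $\sum_i\kappa_i=n$, a $(c_0\kappa)$-selection can be found in deterministic polynomial time. In particular, with $n$ colors we can find a selection that uses each color at most $c_0$ times.
\end{corollary}

We close the section with the application to Tverberg partitions. The reduction is Sarkaria's \cite{Sar}, in the form given in \cite{BO}.

\begin{corollary}
Given points $x_1,\dots,x_N\in\Z^d$ and an integer $h\ge2$ with $N\ge c_0((h-1)(d+1)+1)$, we can compute in deterministic polynomial time a partition of the points into $h$ parts whose convex hulls have a common point.
\end{corollary}
\begin{proof}
Take $u_1,\dots,u_h\in\Z^{h-1}$ whose only linear dependence, up to scaling, is $\sum_ju_j=0$. The color $C_i=\{(x_i,1)\otimes u_j: j\in[h]\}$ lies in dimension $(h-1)(d+1)$ and contains the origin in its convex hull. Apply Theorem \ref{thm.many} in its convex hull form. Put $x_i$ in part $j$ if $(x_i,1)\otimes u_j$ is selected, and place the other points arbitrarily.

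Let $\alpha_i$ be the coefficients of the resulting convex combination, and let $s_j$ be the sum of $\alpha_i(x_i,1)$ over part $j$. Then $\sum_js_j\otimes u_j=0$, which forces $s_1=\dots=s_h$. The last coordinates of these vectors add up to one, so each equals $1/h$. The first $d$ coordinates of $hs_1$ therefore give a point in all $h$ convex hulls.
\end{proof}

\section{Discussion}
\label{sec.discussion}

The two algorithms leave a narrow gap. With quota one, $c_0n$ colors can be handled in polynomial time, while for $n$ colors our bound is $4^n\poly(L)$. The constant $c_0$ comes from the number of cuts that Vaidya's method must retain, and we do not see how to bring it down to one. In Section \ref{sec.few}, the exponential factor arises only because we wait for the type $\kappa$ to occur by chance. A method that samples directly from the cells of that type would remove it.

Two smaller questions are whether Theorem \ref{thm.main} can be derandomized, already for three colors, and whether the averaging step applies to other parameterized linear programs. For games of higher rank it cannot work in general unless PPAD has randomized polynomial time algorithms, since games of rank three are PPAD-hard \cite{Meh}.

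\end{document}
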